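\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\B}{\mathcal B}\newcommand{\C}{\mathcal C}\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}\newcommand{\G}{\mathcal G}\newcommand{\PP}{\mathcal P}
\newcommand{\T}{\mathcal T}\newcommand{\Y}{\mathcal Y}\newcommand{\ZZ}{\mathcal Z}
\newcommand{\un}{\mathbf 1}\newcommand{\id}{\mathrm{id}}\newcommand{\sVec}{\mathrm{sVec}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\End}{\mathrm{End}}\newcommand{\FP}{\mathrm{FPdim}}
\newcommand{\Ind}{\mathrm{Ind}\,}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}

\title{Three-dimensional TQFTs modulo nilpotents}
\author{Claude}
\date{Autonomous unpublished manuscript}

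\begin{document}

\begin{abstract}
We study arbitrary 3-dimensional TQFTs in characteristic zero, assuming neither semisimplicity nor an extension to circles. The state spaces are super vector spaces whose dimension grows at most exponentially with the genus; for ordinary vector spaces this growth is automatic. We attach to such a theory a family of finite ribbon tensor categories with a Hopf algebra, called its residues. A linear combination of 3-manifolds is nilpotent for the theory exactly when it vanishes in every residue. We use this to characterize the perturbative theories: a TQFT is of finite type if and only if one explicit element of the Torelli group acts unipotently in genus three. In particular, if a Dehn twist is unipotent on the torus, the invariant of homology spheres is a linear function of a truncation of the LMO invariant.
\end{abstract}

\maketitle

\section{Introduction and overview}

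The classification of 3-dimensional topological quantum field theories (TQFTs) is an old problem. Reshetikhin and Turaev \cite{RT,Tu} produce a TQFT from any semisimple modular category. Theories which extend to circles are all of this kind \cite{BDSV,Lim}. For the others, Juh\'asz \cite{Ju} gives a description by infinitely many generators and relations, from which it is hard to extract structure.

Two sources of non-semisimple theories have been studied since the 1990s. The first is the coend of a ribbon category. It leads to the functors of Kerler and Lyubashenko \cite{KL} on connected cobordisms, to the theories of \cite{DGGPR} on admissible cobordisms, and to the internal TQFTs of Lallouche \cite{La}, which are defined on all cobordisms and take values in transparent objects. The second source is perturbative. The theory of Rozansky and Witten \cite{RW} has super vector spaces as state spaces, and its invariants are expected to be of finite type, like the coefficients of the LMO invariant \cite{LMO}. Kerler \cite[Chapter 8]{Oh} proposed to study this second class through TQFTs of \emph{finite length}, in which a fixed power of the augmentation ideal of the Torelli group acts by zero.

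In this article we start from a TQFT $Z$ and look for the algebra behind it. We assume only that $\dim Z(\Sigma_g)$ grows at most exponentially, which always holds for theories valued in vector spaces. Let $x$ be a linear combination of connected 3-manifolds with a common connected boundary. Call $x$ \emph{nilpotent} if, for some $n$, inserting $x$ at $n$ places of a connected cobordism always gives zero under $Z$.

The first main result, Theorem~\ref{main1}, is a Nullstellensatz. The theory $Z$ determines functors of Kerler--Lyubashenko type with values in \emph{finite} ribbon tensor categories, and $x$ is nilpotent if and only if all of them kill $x$. So, modulo nilpotents, every such TQFT is governed by finite Hopf-algebraic data.

The second main result, Theorem~\ref{main2}, identifies the perturbative theories. A TQFT is of finite type, and of finite length, as soon as a single mapping class acts unipotently on $Z(\Sigma_3)$. It is enough that a Dehn twist have only one eigenvalue on the torus. One matrix thus forces a bound on the degree which holds for all 3-manifolds, and makes the invariant of homology spheres factor through the LMO invariant. If the theory has no odd states, it forces $Z(M)$ to depend only on homology and linking form.

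These results are not a complete classification. We do not classify the nilpotent thickenings of given residues, and we do not know whether the growth hypothesis can be removed for super vector spaces.

Several ideas come from earlier work. The Hopf algebra structure of the punctured torus is due to Crane--Yetter and Kerler \cite{CY,Ke}. The use of linearly dependent permutation braids is due to Etingof and Penneys \cite{EP}. The localization in Proposition~\ref{envelope} is O'Sullivan's \cite{OS}, who treats symmetric categories; see \cite{CEO} for the question of which tensor ideals are kernels of functors to abelian categories. Proposition~\ref{finite} is modelled on the Kreimer--Takeuchi theorem \cite{KT}. Proposition~\ref{engel} builds on the study of simple projective objects by Gainutdinov and Runkel \cite{GR}.

Section 2 contains the categorical tools and Section 3 the topological ones. In Section 4 we state the two main theorems, construct the residues and give the proofs. Section 5 gives applications to homology spheres and to theories valued in vector spaces.

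\section{Categorical preliminaries}

We fix an algebraically closed field $\Bbbk$ of characteristic zero. The letter $K$ denotes an extension of $\Bbbk$. Braidings are written $c$ and twists $\theta$.

\subsection{Tensor categories}
A \emph{tensor category} over $K$ is a rigid abelian $K$-linear monoidal category with $\End(\un)=K$ whose objects have finite length \cite{EGNO}. Tensor subcategories are closed under subquotients. Two objects \emph{centralize} each other if their double braiding is the identity. An object is \emph{transparent} if it centralizes all objects. We write $\sVec$ for the category of finite-dimensional super vector spaces and $\Pi$ for its odd line.

If $\D$ is braided, its Drinfeld center $\ZZ(\D)$ contains the objects $(X,c_{X,-})$ and the objects $\bar X=(X,c_{-,X}^{-1})$. These two copies of $\D$ are the centralizers of each other.

We use the following known results, for $K$ algebraically closed.
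\begin{enumerate}
\item[(F1)] The center of a finite tensor category is non-degenerate and unimodular \cite{ENO}. Each of its tensor subcategories equals its double centralizer \cite{Sh1}.
\item[(F2)] The center of a unimodular finite ribbon category is ribbon for the induced twist \cite[Lemma 5.9, Theorem 5.11]{Sh2}.
\item[(F3)] Let $\Y$ be a non-degenerate finite ribbon category. Let $\eta_X\in\End(\id_\Y)$ be the operator which encircles a strand by a loop colored $X$. Then $\eta$ is an injective algebra map $K_0(\Y)\otimes K\to\End(\id_\Y)$. There is a linear automorphism $\mathsf S$ of $\End(\id_\Y)$ such that
\[\mathsf{STS}=\xi\,\mathsf T^{-1}\mathsf S\mathsf T^{-1},\qquad \xi\in K^\times,\]
where $\mathsf T$ is multiplication by $\theta^{\pm1}$. For $X$ simple, $\phi_X=\mathsf S^{-1}\eta_X$ satisfies $z\phi_X=z_X\phi_X$ for all $z\in\End(\id_\Y)$, where $z_X\in K$ is the value of $z$ on $X$. See \cite{Ly,GR}.
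\item[(F4)] Let $\T$ be a symmetric tensor category containing $\sVec$, and let $X\in\T$ be killed by a Schur functor. There is a non-zero commutative algebra $A\in\Ind\T$ such that the module $A\otimes X$ is a sum of copies of $A$ and $A\otimes\Pi$ \cite[Proposition 2.9]{De2}.
\item[(F5)] In a finite tensor category, $\mathrm{Ext}^1(\un,\un)=0$ \cite[Theorem 4.4.1]{EGNO}. A finite-dimensional cocommutative Hopf superalgebra has the form $\Lambda(V)\rtimes K[G]$, where $V$ is the space of primitive elements, which is purely odd \cite{Ko}.
\item[(F6)] If $L$ is a Hopf algebra in a braided tensor category, then $L\cong I\otimes L^*$ as right $L^*$-modules, with $I$ invertible \cite{BKLT}.
\end{enumerate}

\subsection{Moderate categories}
For $s\in S_n$, let $\beta_s$ be its positive permutation braid. An additive $\Bbbk$-linear rigid braided category is \emph{moderate} if, for every object $X$, the $n!$ endomorphisms $\beta_s$ of $X^{\otimes n}$ are linearly dependent for some $n$. It is \emph{integral} if $\id_\un\neq0$ and tensor products of non-zero morphisms are non-zero.

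\begin{lemma}\label{split}
Let $f\colon X\to Y$ be a morphism of a non-zero moderate category. There are a non-zero morphism $e\colon U\to\un$ and a morphism $g\colon U\otimes Y\to X$ such that
\[e\otimes f=f\,g\,(\id_U\otimes f).\]
\end{lemma}

\begin{proof}
We may assume $f\ne0$. Let $n\geq2$ be minimal such that the morphisms $f^{\otimes n}\beta_s$ are dependent. Write $c_1,\dots,c_{n-1}$ for the generators of the braid group $B_n$, and put $\gamma_i=c_{n-1}\cdots c_i$ and $\gamma_n=1$. Each permutation braid is uniquely a permutation braid of $B_{n-1}$ times some $\gamma_i$. So a dependence relation reads
\[\sum_i f^{\otimes n}(b_i\otimes\id)\gamma_i=0.\]
Fix $i$ with $b_i\neq0$. By minimality, $f^{\otimes(n-1)}b_i\neq0$.

For $l<j$, the braid relations give
\[\gamma_l\gamma_j^{-1}=(c_{j-1}^{-1}\cdots c_{n-2}^{-1})\,c_{n-1}\,(c_{n-2}\cdots c_l).\]
Hence $\gamma_j\gamma_i^{-1}\in B_{n-1}c_{n-1}^{\pm1}B_{n-1}$ for all $j\ne i$. Composing the relation with $\gamma_i^{-1}$, we get
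\[f^{\otimes(n-1)}b_i\otimes f=\sum_{j\neq i}(p_j\otimes\id_Y)\bigl(f^{\otimes(n-2)}\otimes c^{\pm1}(f\otimes f)\bigr)(q_j\otimes\id_X)\]
for some endomorphisms $p_j$ of $Y^{\otimes(n-1)}$ and $q_j$ of $X^{\otimes(n-1)}$.

Put $U=(Y^{\otimes(n-1)})^*\otimes X^{\otimes(n-1)}$ and bend the first $n-1$ outputs into inputs. The left side becomes $e\otimes f$ with $e\neq0$. Since $c^{\pm1}(f\otimes f)=(\id_Y\otimes f)c^{\pm1}(\id_X\otimes f)$, each term on the right becomes $f\,g_j(\id_U\otimes f)$ for some $g_j$.
\end{proof}

\begin{lemma}\label{length}
In a rigid abelian braided category with simple unit, let $0=X_0\subsetneq X_1\subsetneq\dots\subsetneq X_\ell\subset X$. Then at least $(\ell m)!/(m!)^\ell$ permutation braids are linearly independent on $X^{\otimes\ell m}$.
\end{lemma}

\begin{proof}
Consider words $w$ in which each of $1,\dots,\ell$ occurs $m$ times, and put $X_w=\bigotimes_iX_{w_i}$. The projection $X_w\to\bigotimes_i X/X_{w'_i-1}$ is non-zero exactly when $w_i\geq w'_i$ for all $i$, that is, when $w=w'$. Now $\beta_s$ maps $X_{w}$ onto $X_{sw}$. So braids giving different words $sw$ are independent.
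\end{proof}

\begin{proposition}\label{envelope}
\begin{enumerate}
\item[(a)] An essentially small moderate integral category $\PP$ has a faithful linear braided functor to a moderate braided tensor category over some field $K$.
\item[(b)] Let $\D$ be a moderate braided tensor category. Let $A\in\Ind\D$ be a transparent commutative algebra which is simple as a module over itself. Then the free modules $A\otimes X$, for $X\in\D$, generate a moderate braided tensor category of $A$-modules over the field $\End_A(A)$.
\end{enumerate}
\end{proposition}

\begin{proof}
In case (a), let $\G$ be the category of linear presheaves on $\PP$ with the convolution product. In case (b), let $\G$ be the category of $A$-modules and $\PP$ the subcategory of the $A\otimes X$. In both cases $\otimes$ preserves colimits, and every object of $\G$ is a filtered colimit of cokernels of morphisms of $\PP$.

Let $N$ be the cokernel of a morphism $f\colon X\to Y$ of $\PP$, and take $e,g$ from Lemma~\ref{split}. For $M'\subset M$ in $\G$, let $R$ be the kernel of $N\otimes M'\to N\otimes M$. We claim that
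\begin{equation}\label{tor}e\otimes\id_R=0.\end{equation}
Indeed, $R=\tilde R/(f\otimes\id)(X\otimes M')$, where $\tilde R=(Y\otimes M')\cap(f\otimes\id)(X\otimes M)$. On $U\otimes\tilde R$ the map $e\otimes\id$ agrees with $fg\otimes\id$, and the latter lands in $(f\otimes\id)(X\otimes M')$.

In case (b) the unit is simple, so $e$ is onto and $R=0$. Thus $\otimes$ is exact.

In case (a), call $M$ \emph{null} if for each $m\colon X\to M$ with $X\in\PP$ there is a non-zero $e\colon U\to\un$ in $\PP$ with $e\otimes m=0$. By integrality, null objects form a Serre subcategory closed under sums. By rigidity this subcategory is stable under tensoring with $\PP$, hence with any object. By \eqref{tor}, $\otimes$ is exact modulo null objects. It therefore induces an exact braided product on the quotient of $\G$ by null objects, and we replace $\G$ by this quotient. The image of a non-zero morphism of $\PP$ is not null, so $\PP\to\G$ is faithful. The cokernel of a non-zero $e\colon U\to\un$ is null, so the unit of $\G$ is simple.

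In both cases $\G$ now has an exact product and a simple unit. Its dualizable objects are then closed under kernels and cokernels \cite[Corollary 2.36]{BEO}, so they form a rigid abelian category. In it, take the subquotients of objects of $\PP$. They inherit the dependence of permutation braids, so they have finite length by Lemma~\ref{length} with $m=1$.
\end{proof}

Taking a field extension for $A$ in (b), we may extend scalars freely.

\subsection{Unipotent twists}
In this subsection $K$ is algebraically closed.

\begin{proposition}\label{engel}
Let $\E$ be a unimodular finite ribbon category whose transparent objects form $\sVec$. If the twist of every object is unipotent, then the only simple objects of $\E$ are $\un$ and $\Pi$.
\end{proposition}

\begin{proof}
By (F1) and (F2), fact (F3) applies to $\Y=\ZZ(\E)$. The double braiding with $\Pi$ is an involution, and it defines a grading $\Y=\Y_0\oplus\Y_1$. The two copies of $\E$ generate a subcategory with centralizer $\sVec$. By (F1) this subcategory is $\Y_0$. The two copies centralize each other, so $\theta$ is unipotent on $\Y_0$. Since $\theta_\Pi=1$, we have $\dim\Pi=-1$. Hence $\eta_\Pi$ is $-1$ on $\Y_0$ and $+1$ on $\Y_1$.

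Regard Frobenius--Perron dimensions as elements of $K$. Put $R_i=\sum\FP(X)[P_X]$, where $X$ runs over the simple objects of $\Y_i$ and $P_X$ is the projective cover. By \cite[\S6.1]{EGNO},
\begin{equation}\label{regular}[Y]R_0=\FP(Y)R_j\qquad\text{for }Y\in\Y_j.\end{equation}
So, with $D=\FP(R_0)$, the element $p=\eta_{R_0}/D$ is a non-zero idempotent. On each object it factors through a projective object. Hence all objects in the blocks cut out by $p$ are projective, and these blocks correspond to a set $\mathcal Q$ of simple projective objects.

For $Y\in\Y_0$ and $Q\in\mathcal Q$, equation \eqref{regular} shows that $\eta_Y$ acts on $Q$ by $\FP(Y)$. Taking $Y=\Pi$ gives $\mathcal Q\subset\Y_1$. By (F3), $\phi_Q$ is a non-zero multiple of the idempotent of the block of $Q$. Therefore $\mathsf{ST}p=\eta_z$ for a non-zero combination $z$ of the classes $[Q]$, $Q\in\mathcal Q$.

The element $\mathsf S^{-1}p$ is a combination of the $\phi_X$ with $X\in\Y_0$, so it is fixed by $\mathsf T$. Thus
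\[\eta_z=\mathsf{STS}(\mathsf S^{-1}p)=\xi\,\mathsf T^{-1}p.\]
It follows that $p\,\eta_z=\eta_z$, that is, $Dz=zR_0=\FP(z)R_1$. So $R_1$ is a multiple of $z$. Every simple object of $\Y_1$ occurs in $R_1$, hence belongs to $\mathcal Q$.

Consequently, for $Y\in\Y_0$, the operator $\eta_Y+\eta_{\Pi\otimes Y}$ is $0$ on $\Y_0$ and is the scalar $2\FP(Y)$ on $\Y_1$. Injectivity of $\eta$ gives
\[[Y]+[\Pi\otimes Y]=\FP(Y)([\un]+[\Pi]),\]
which proves the claim.
\end{proof}

\begin{lemma}\label{local}
Let $\D\supset\sVec$ be a finite braided tensor category whose simple objects are $\un$ and $\Pi$. A Hopf algebra $A\in\D$ with nilpotent augmentation ideal $J$ lies in $\sVec$.
\end{lemma}

\begin{proof}
The graded Hopf algebra $\mathrm{gr}A=\bigoplus J^i/J^{i+1}$ is generated by the primitive subobject $Q=J/J^2$. Suppose that $Q''/Q'\cong\un$ for some $Q'\subset Q''\subset Q$. Then $\mathrm{gr}A/(Q')$ contains a non-zero even primitive element. It generates a polynomial algebra, which contradicts finite length. So all composition factors of $Q$ are $\Pi$, and $Q\cong\Pi^{\oplus n}$ by (F5).

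Hence $\mathrm{gr}A$ lies in $\sVec$ and is an exterior algebra, so $A$ has length $2^n$. The primitive subobject $Q^*\subset A^*$ generates an exterior algebra of the same length. Thus $A^*$, and with it $A$, lies in $\sVec$.
\end{proof}

\subsection{Handle structures}
We isolate the properties of a coend that we need.

\begin{definition}
A \emph{handle structure} on a ribbon category is a Hopf algebra $(H,m,u,\Delta,\varepsilon)$ with a natural right coaction $\delta_X\colon X\to X\otimes H$ on all objects, subject to the following conditions.
\begin{enumerate}
\item[(H1)] $\delta_\un=u$, and $\delta_{X\otimes Y}$ is the tensor product of the coactions $\delta_X$ and $\delta_Y$.
\item[(H2)] For a right $H$-module $(M,r)$, put
\[\sigma^M_X=(\id_X\otimes r)(c_{M,X}\otimes\id_H)(\id_M\otimes\delta_X).\]
If $N$ is another module, then $\sigma^M_N\colon M\otimes N\to N\otimes M$ is $H$-linear.
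\item[(H3)] There are forms $v\colon H\to\un$ and $w\colon H\otimes H\to\un$, with $vu=1$ and $w(u\otimes\id)=\varepsilon$, such that $\theta_X=(\id\otimes v)\delta_X$ and
\[c_{Y,X}c_{X,Y}=(\id\otimes w)(\id\otimes c_{H,Y}\otimes\id)(\delta_X\otimes\delta_Y).\]
\item[(H4)] $H$ has a non-degenerate Hopf pairing.
\end{enumerate}
An object $X$ is \emph{neutral} if $\delta_X=\id_X\otimes u$.
\end{definition}

The coend of a modular category, semisimple or not, is an example. By (H3), neutral objects are transparent and have trivial twist. By (H1), $M\mapsto(M,\sigma^M)$ is a monoidal functor from $H$-modules to the center. By (H2), $\sigma$ is a braiding on $H$-modules, and this functor is braided.

Twists and handle structures pass to the categories built in Proposition~\ref{envelope}, provided in case (b) that $A$ is neutral. Indeed, natural transformations extend along colimits. The axioms persist because every object is a quotient of a sum of objects $X\in\PP$, and every module is a quotient of a sum of modules $X\otimes H$.

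\section{Topological preliminaries}

\subsection{TQFTs and connected cobordisms}
A \emph{TQFT} is a symmetric monoidal functor $Z$ from oriented 3-cobordisms to $\sVec$ over $\Bbbk$. We allow the signature anomaly. So surfaces carry a Lagrangian subspace, cobordisms carry an integer weight \cite[IV.9]{Tu}, and raising the weight by one multiplies $Z$ by a fixed scalar. Weights are zero unless they arise from a gluing. We say that $Z$ has \emph{exponential growth} if the total dimension satisfies $\dim Z(\Sigma_g)\leq aC^g$ for some constants $a$ and $C$.

Let $\B$ be the ribbon category of connected weighted cobordisms between the surfaces $\Sigma_{g,1}$ with one boundary circle \cite{CY,Ke,KL}. Its objects are the tensor powers of $H=\Sigma_{1,1}$. A morphism $M\colon H^{\otimes g}\to H^{\otimes h}$ is a 3-manifold with boundary $\Sigma_{g+h}$, so it defines a vector $Z(M)\in Z(\Sigma_{g+h})$.

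Composing or tensoring $M$ with a fixed morphism amounts to gluing a fixed cobordism to $\partial M$. Hence the linear combinations $x$ with $Z(x)=0$ form a tensor ideal of $\Bbbk[\B]$. Let $\C_Z$ be the quotient, with finite direct sums adjoined. We have
\begin{equation}\label{growth}\dim\Hom_{\C_Z}(H^{\otimes g},H^{\otimes h})\leq\dim Z(\Sigma_{g+h}).\end{equation}
In particular, $\C_Z$ is moderate when $Z$ has exponential growth.

\subsection{The handle structure of cobordisms}
The object $H$ is a Hopf algebra with a non-degenerate Hopf pairing \cite{CY,Ke}. Its structural morphisms are presented by the tangles which define those of a coend.

The coaction $\delta_X$ is obtained from $X\times[0,1]$ by drilling a tunnel which leaves the top, runs once parallel to $\partial X$, and returns to the top. It is natural because the tunnel lies in a collar of the vertical boundary. It is dual to the adjoint action studied in \cite{Ha2,BBDP}. Identities (H1) and (H3) hold by the same isotopies of tangles as for a coend.

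To see (H2), allow cobordisms to contain a ribbon arc, and let $P$ be the disc with one marked point. The coaction is still natural and monoidal. So $\sigma^M_N$ is a morphism of the center, and it commutes with the half-braidings at $P$. After bending $P$, the half-braiding of a module is its action precomposed with a fixed morphism $P^*\otimes P\to H$, in which the arc clasps the tunnel. Drilling out the arc turns this morphism into $\id_H$. Thus $\sigma^M_N$ is $H$-linear.

Therefore $\B$ and $\C_Z$ carry a handle structure.

\subsection{Two useful morphisms}
For surgery on $Y$-graphs, also called Borromean surgery, we refer to \cite{Ma,Ha1,GGP}. It does not change homological data or weights. The TQFT $Z$ has \emph{degree at most $d$} if
\[\sum_{S\subset\{0,\dots,d\}}(-1)^{|S|}Z(M_S)=0\]
for every connected cobordism $M$ containing $d+1$ disjoint $Y$-graphs. Here $M_S$ is the result of surgery on the graphs indexed by $S$. We say that $Z$ is of \emph{finite type} if this holds for some $d$. Put
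\[y=\delta_H-\id_H\otimes u\ \in\ \Hom_{\C_Z}(H,H\otimes H).\]

\begin{lemma}\label{ysurgery}
$Z$ has degree at most $d$ if and only if $y^{\otimes(d+1)}=0$.
\end{lemma}

\begin{proof}
The manifold $\id_H\otimes u$ is $\Sigma_{1,1}\times[0,1]$ with a trivial tunnel, a handlebody of genus three. To obtain $\delta_H$, one band-sums the tunnel with the boundary of a parallel copy of $\Sigma_{1,1}$. This is surgery on a $Y$-graph whose leaves are the two cores of $\Sigma_{1,1}$ and a meridian of the tunnel \cite{Ha1,CT}. This graph is a spine of the handlebody.

So $y^{\otimes(d+1)}$ is, up to sign, the alternating sum for a boundary connected sum of $d+1$ neighborhoods of $Y$-graphs. Any $d+1$ disjoint $Y$-graphs in a connected cobordism lie in such a submanifold, and the lemma follows by gluing.
\end{proof}

The second morphism is
\[\mu=(\id_H\otimes m\,c_{H,H}^{-1})(\delta_H\otimes\id_H)\ \in\ \End(H\otimes H).\]
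It is the mapping class of $\Sigma_{2,1}$ which drags the first handle once along a non-separating simple curve of the second handle. Thus it is a bounding pair map times a power of the twist around the first handle. It lies in the Torelli group and is a product of powers of three commuting Dehn twists. We also write $\mu$ for its extension by the identity to the closed surface $\Sigma_3$.

\begin{lemma}\label{drag}
If $\mu$ is unipotent on $Z(\Sigma_3)$, then $(\mu-1)^n(\id_H\otimes u)=0$ in $\C_Z$ for some $n$. The hypothesis holds if a Dehn twist has only one eigenvalue on $Z(\Sigma_1)$.
\end{lemma}

\begin{proof}
The space $\Hom_{\C_Z}(H,H\otimes H)$ embeds in $Z(\Sigma_3)$, and composition with $\mu$ corresponds to the action of $\mu$. This gives the first claim.

Let $\gamma$ be a simple closed curve on a surface $\Sigma$. The cylinder of $t_\gamma^j$ is obtained from $\Sigma\times[0,1]$ by removing a solid torus around $\gamma\times\{1/2\}$ and regluing it with the $j$-th power of the longitudinal twist. With Lagrangians containing $\gamma$ and the longitude, no weight is created. So every polynomial which kills the twist on $Z(\Sigma_1)$ kills $t_\gamma$ on $Z(\Sigma)$.

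If the twist has one eigenvalue, it follows that $\mu$ has one eigenvalue on $Z(\Sigma_3)$. Since $\mu(u\otimes u)=u\otimes u$, the map $\mu$ fixes the vector of the handlebody $u^{\otimes3}$. This vector is non-zero unless $Z$ vanishes on all non-empty surfaces, because $\varepsilon u=\id_\un$. So the eigenvalue is $1$.
\end{proof}

\section{Residues of a TQFT}

\subsection{Organization and main results}
We first define residues and state the two theorems. We then construct enough residues, show that they are finite, and determine them when $\mu$ is unipotent.

\begin{definition}[Residue]
A \emph{residue} of $Z$ is a $\Bbbk$-linear ribbon functor $F\colon\C_Z\to\D$ such that:
\begin{enumerate}
\item[(R1)] $\D$ is a ribbon tensor category over an algebraically closed field $K$, with a handle structure preserved by $F$;
\item[(R2)] the neutral objects of $\D$ form $\sVec$, and $\D$ is generated by $H$ and $\Pi$;
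\item[(R3)] $\D$ is finite.
\end{enumerate}
\end{definition}

\begin{theorem}\label{main1}
Let $Z$ be a TQFT with $\dim Z(\Sigma_g)\leq aC^g$. A morphism $x$ of $\C_Z$ satisfies $x^{\otimes n}=0$ for some $n$ if and only if $F(x)=0$ for every residue $F$ of $Z$. Moreover, $\FP(H)\leq C^2$ in every residue.
\end{theorem}

\begin{theorem}\label{main2}
For a TQFT $Z$ of exponential growth, the following are equivalent.
\begin{enumerate}
\item[(i)] $Z$ is of finite type.
\item[(ii)] There is $d$ such that, in every genus, the $(d+1)$-st power of the augmentation ideal of the Torelli group acts by zero on $Z(\Sigma_g)$.
\item[(iii)] The mapping class $\mu$ is unipotent on $Z(\Sigma_3)$.
\item[(iv)] Every residue of $Z$ has target $\sVec$.
\end{enumerate}
They all hold if a Dehn twist has only one eigenvalue on $Z(\Sigma_1)$.
\end{theorem}

\begin{remarks}
\begin{enumerate}
\item Since $\D$ is generated by $H$ and $\Pi$, the Hopf algebra $H$ need not be the coend of $\D$. This already happens for abelian Chern--Simons theory, where $H$ is a group algebra in $\sVec$. Lemma~\ref{center} gives the property of the coend which survives.
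\item The proof of Theorem~\ref{main1} uses only the bound \eqref{growth}. It applies to any quotient of $\Bbbk[\B]$ by a tensor ideal whose morphism spaces grow at most exponentially.
\end{enumerate}
\end{remarks}

\subsection{Construction of residues}

\begin{proposition}\label{exist}
Let $Z$ have exponential growth, and let $x$ be a morphism of $\C_Z$ with $x^{\otimes n}\neq0$ for all $n$. There is a functor $F$ satisfying (R1) and (R2) with $F(x)\neq0$.
\end{proposition}

\begin{proof}
Choose a tensor ideal $\mathfrak p$ which is maximal among those containing no power of $x$. If $f,g\notin\mathfrak p$, then $\mathfrak p+(f)$ and $\mathfrak p+(g)$ both contain a power of $x$. Using the braiding, so does $\mathfrak p+(f\otimes g)$. Hence $\C_Z/\mathfrak p$ is integral.

By Proposition~\ref{envelope}(a), it embeds faithfully in a moderate ribbon tensor category $\D$ with a handle structure. Extend scalars to an algebraically closed field. Then replace $\D$ by $\D\boxtimes\sVec$, with $\Pi$ neutral.

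The neutral objects form a symmetric tensor subcategory $\T$. For $X\in\T$, some group algebra $K[S_n]$ acts on $X^{\otimes n}$ with a non-zero kernel, so a Schur functor kills $X$. Take the tensor product of the algebras given by (F4) for all $X\in\T$, and let $A\in\Ind\T$ be its quotient by a maximal ideal. As $\T$ is closed under subobjects, $A$ is a simple $A$-module in $\Ind\D$.

Apply Proposition~\ref{envelope}(b) to $A$. A neutral $A$-module lies in $\Ind\T$. It is therefore a quotient of a sum of copies of the simple modules $A$ and $A\otimes\Pi$, and so is itself such a sum. Thus the neutral objects of the new category form $\sVec$. This remains true after extending scalars to an algebraic closure.

All functors used after $\C_Z/\mathfrak p$ are faithful, so $x$ has non-zero image. The final category is generated by $H$ and $\Pi$.
\end{proof}

\begin{proposition}\label{finite}
Conditions (R1) and (R2) imply (R3).
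\end{proposition}

\begin{proof}
We work with right $H$-comodules in $\D$. Write $X^\delta$ for the comodule $(X,\delta_X)$. Auxiliary objects without a superscript carry the trivial coaction.

The largest neutral subobject of $X'\otimes X^*$ is $\bigoplus_{i=0,1}\Hom(\Pi^i,X'\otimes X^*)\otimes\Pi^i$. By duality, the map $a\otimes b\mapsto(\id\otimes b)(a\otimes\id)$ is therefore an isomorphism
\begin{equation}\label{kunneth}
\bigoplus_{i=0,1}\Hom(V,V'\otimes\Pi^i)\otimes\Hom(\Pi^i\otimes X,X')\ \cong\ \Hom^H(V\otimes X^\delta,V'\otimes X'^\delta).
\end{equation}

Let $L\subset H$ be the sum of the images of the coefficient maps $X^*\otimes X\to H$ of all the comodules $X^\delta$. It is a Hopf subalgebra, which we view as a comodule by its coproduct. Since $H$ has finite length, one object $X_0$ suffices to span $L$. So there is a colinear epimorphism
\[p\colon W=X_0^*\otimes X_0^\delta\to L.\]

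By (F6), $L$ is the free $L^*$-module on an invertible subobject $I$. Write the inverse image of $I$ in $W$ as $U\otimes I$. Its inclusion extends to a colinear map $s\colon U\otimes L\to W$ with $ps=e\otimes\id_L$, where $e\colon U\to\un$ is onto. Put
\[\psi=s\,(\id_U\otimes e\otimes p)\colon\ U\otimes U\otimes W\to W.\]
It is colinear, and it is non-zero because $p\psi=e\otimes e\otimes p$.

Let $X\in\D$. The comodules $L\otimes X^\delta$ and $X\otimes L$ are isomorphic, as for any Hopf algebra. Since $e\otimes\id_L$ factors through $W$, the map $e\otimes\id_{L\otimes X^\delta}$ factors colinearly through $X\otimes W$. Hence $\psi\otimes\id_{X^\delta}$ factors colinearly through $(U\otimes X\otimes X_0^*)\otimes X_0^\delta$.

Using \eqref{kunneth}, write $\psi=\sum_j a_j\otimes b_j$ with the $a_j$ linearly independent and $b_1\ne0$. Then $\psi\otimes\id_{X^\delta}$ corresponds to $\sum_j a_j\otimes(b_j\otimes\id_X)$. Expand the two maps of the above factorization by \eqref{kunneth} and compare. We find that $b_1\otimes\id_X$ is a sum of morphisms which factor through $X_0$ or $\Pi\otimes X_0$.

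Let $Y\neq0$ be the image of $b_1$. We have shown that, for every $X$, the object $Y\otimes X$ is a subquotient of a finite sum of copies of $X_1=X_0\oplus(\Pi\otimes X_0)$. Any object $X'$ embeds in $Y\otimes Y^*\otimes X'$, so it is such a subquotient too. A tensor category with this property is finite \cite[Proposition 2.14]{De1}.
\end{proof}

From now on $\D$ is the target of a residue. Let $\E$ be the centralizer of $\Pi$ in $\ZZ(\D)$.

\begin{lemma}\label{center}
The objects of $\E$ are the subquotients of the objects $(M,\sigma^M)$, where $M$ is an $H$-module. The category $\E$ is unimodular, and its transparent objects form $\sVec$.
\end{lemma}

\begin{proof}
The double braiding of $\bar X$ with $(M,\sigma^M)$ is
\begin{equation}\label{monodromy}
\mu_{X,M}=(\id_X\otimes r\,c_{M,H}^{-1})(\delta_X\otimes\id_M).
\end{equation}
An object which centralizes all modules with trivial action is of the form $\bar X$. It centralizes the regular module only if $X$ is neutral, since $\mu_{X,H}(\id\otimes u)=\delta_X$. Conversely, neutral objects centralize all modules. So the tensor subcategory generated by the modules has centralizer $\sVec$.

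By (F1) this subcategory is $\E$, and its transparent objects form $\sVec$. Finally, $\E$ is a direct summand of the unimodular category $\ZZ(\D)$, so it has the same projective cover of $\un$.
\end{proof}

\begin{lemma}\label{twosimples}
If $(\mu-1)^n(\id_H\otimes u)=0$ in $\D$, then the only simple objects of $\E$, and hence of $\D$, are $\un$ and $\Pi$.
\end{lemma}

\begin{proof}
The map $r\,c^{-1}$ is a left action of $H$ for the product $m\,c^{-1}$. So \eqref{monodromy} gives
\[\mu_{H,M}^j=(\id\otimes r\,c^{-1})\bigl(\mu^j(\id\otimes u)\otimes\id_M\bigr)\qquad\text{for all }j\geq0,\]
and $\mu_{H,M}$ is unipotent. By Lemma~\ref{center}, the double braiding of $\bar H$ with any object of $\E$ is unipotent.

The pivotal structure of $\D$ gives a balancing $\vartheta$ of $\ZZ(\D)$: the map $\vartheta_W$ is the right partial trace of the half-braiding of $W$ with itself. By naturality of half-braidings,
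\begin{equation}\label{fixed}g\,\vartheta_W=g\qquad\text{for every morphism }g\colon W\to\un\text{ of }\D.\end{equation}

Let $t$ be the semisimple part of $\vartheta$. For $W\in\E$, the identity $t_{W\otimes\bar X}=t_W\otimes t_{\bar X}$ holds for $X=H$ and $X=\Pi$, since in both cases the double braiding is unipotent. It passes to tensor products, sums and subquotients, so it holds for all $X\in\D$. In particular, $X\mapsto t_{\bar X}$ is a monoidal automorphism of $\id_\D$. Divide $\vartheta$ by the automorphism that it induces on $\ZZ(\D)$. The new balancing still satisfies \eqref{fixed}, and now $t_{W\otimes\bar X}=t_W\otimes\id$.

Let $W\in\E$ be simple, and let $X$ be the dual of its underlying object. Applying \eqref{fixed} to the evaluation $W\otimes\bar X\to\un$ gives $t_W=1$. So $\vartheta$ is unipotent on $\E$.

Transposing $\vartheta_{W^*}$ defines a second unipotent balancing $\vartheta'$. The unipotent square root of $\vartheta\vartheta'$ is a self-dual balancing, that is, a ribbon twist. Proposition~\ref{engel} now applies to $\E$. The statement for $\D$ follows, since $X\mapsto\bar X$ embeds $\D$ in $\E$.
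\end{proof}

\begin{proposition}\label{neutral}
If $(\mu-1)^n(\id_H\otimes u)=0$ in $\D$, then $\D=\sVec$.
\end{proposition}

\begin{proof}
By (R2) it suffices to show that $H$ lies in $\sVec$.

Let $M$ be a simple $H$-module. For each module $N$, the difference between the double braiding and the identity of $M\otimes N$ gives a map $M\to M\otimes N\otimes N^*$. By (H2) these maps are $H$-linear, so their common kernel is a submodule. By Lemma~\ref{twosimples}, the image of $M$ in $\E$ has a subobject $\un$ or $\Pi$, and this subobject lies in the kernel. Thus $M$ is transparent. By Lemma~\ref{center}, every transparent module $M$ has its underlying object in $\sVec$, and $\sigma^M=c_{M,-}$.

Let $O\subset H^*$ be spanned by the matrix coefficients of the transparent modules. It is a Hopf subalgebra lying in $\sVec$. For $M$ transparent, (H2) says that $c_{M,H}$ is $H$-linear for the regular module $H$. This means that the coefficients of $M$ are central in $H^*$. So $O$ is central, and by (F5) we have $O^*=\Lambda(V)\rtimes K[G]$ for a finite group $G$.

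All simple $H$-modules are $O^*$-modules. Up to tensoring with $\Pi$, they are therefore irreducible representations of $G$. On the other hand, the idempotents of $O$ span a central Hopf subalgebra $K^G$ of $H^*$. By (H4), $H$ contains such a subalgebra too, with minimal idempotents $e_g$ for $g\in G$. Each of the $|G|$ factors of $H=\bigoplus He_g$ has a simple module. Hence $G$ is abelian, and each factor has exactly one simple module up to $\Pi$, given by a character $\chi_g\colon H\to\un$.

The factor $He_1$ is a quotient Hopf algebra of $H$ whose simple modules are trivial. Its augmentation ideal is thus nilpotent, and $He_1\in\sVec$ by Lemma~\ref{local}. The algebra automorphisms $(\chi_g\otimes\id)\Delta$ of $H$ permute the $e_h$ transitively. So every factor is isomorphic to $He_1$, and $H\in\sVec$.
\end{proof}

\subsection{Proof of the two main theorems}

\begin{proof}[Proof of Theorem~\ref{main1}]
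In a tensor category, tensor powers of a non-zero morphism are non-zero. So a nilpotent morphism vanishes in every residue. The converse follows from Propositions~\ref{exist} and~\ref{finite}.

Let $\ell$ be the length of $H^{\otimes g}$ in a residue. Lemma~\ref{length} and \eqref{growth} give $(\ell m)!/(m!)^\ell\leq aC^{2g\ell m}$ for all $m$. Letting $m\to\infty$, we get $\ell\leq C^{2g}$. Since $\FP(H)^g$ is at most a constant times $\ell$, we conclude that $\FP(H)\leq C^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
(i)$\Rightarrow$(ii). The cylinder of a Torelli element is obtained from the trivial cylinder by $Y$-surgeries \cite{Ha1,MM}. So a product $(f_0-1)\cdots(f_d-1)$, with the $f_i$ in the Torelli group, is a linear combination of alternating sums over $d+1$ disjoint $Y$-graphs.

(ii)$\Rightarrow$(iii) is clear, and (iii)$\Rightarrow$(iv) follows from Lemma~\ref{drag} and Proposition~\ref{neutral}.

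(iv)$\Rightarrow$(i). In every residue $H$ is neutral, so $y$ vanishes. By Theorem~\ref{main1}, $y$ is nilpotent, and Lemma~\ref{ysurgery} applies.

The last assertion follows from Lemma~\ref{drag}.
\end{proof}

\section{Applications to homology spheres and to vector spaces}

\subsection{Homology spheres and the LMO invariant}

\begin{corollary}
Let $Z$ be a TQFT of exponential growth. Suppose that $\mu$ is unipotent on $Z(\Sigma_3)$, or that a Dehn twist has only one eigenvalue on $Z(\Sigma_1)$. Then there are an integer $n$ and a linear form $\lambda$ on trivalent Jacobi diagrams of degree at most $n$ such that
\[Z(M)=\lambda\bigl(Z^{\mathrm{LMO}}_{\leq n}(M)\bigr)\]
for every integral homology sphere $M$.
\end{corollary}

\begin{proof}
By Theorem~\ref{main2}, $Z$ is of finite type. On integral homology spheres and in characteristic zero, this agrees with Ohtsuki's notion of finite type \cite{Ha1,GGP}. The LMO invariant is universal for such invariants \cite{Le}.
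\end{proof}

\subsection{Theories with values in vector spaces}
For TQFTs in Atiyah's original sense, no growth hypothesis is needed.

\begin{corollary}
Let $Z$ be a TQFT whose state spaces are purely even.
\begin{enumerate}
\item[(a)] $Z$ has exponential growth, so Theorems~\ref{main1} and~\ref{main2} apply to it.
\item[(b)] If $\mu$ is unipotent on $Z(\Sigma_3)$, then the algebra $Z(S^2)$ is semisimple and all Torelli groups act trivially. Moreover, for $M$ closed and connected, $Z(M)$ depends only on $H_1(M;\mathbb Z)$ and its linking form.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) We have $\dim Z(\Sigma_g)=Z(\Sigma_g\times S^1)$. Cut this manifold into two solid tori and $g$ copies of $\Sigma_{1,2}\times S^1$, with meridional Lagrangians on the tori. Then $\dim Z(\Sigma_g)$ is a matrix coefficient of the $g$-th power of one operator on $Z(\Sigma_1)$. So these integers satisfy a linear recurrence, and they grow at most exponentially.

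(b) By Theorem~\ref{main2}, $Z$ has some finite degree $d$. The commutative Frobenius algebra $A=Z(S^2)$ acts on every state space. Suppose that $A$ has a local factor $eA$ which is not a field. Connected sum with $S^1\times S^2$ is multiplication by the handle element of $A$. The component of this element in $eA$ lies in the socle, so it has square zero.

The manifold $\Sigma_g\times S^1$ is obtained from $\#^{2g+1}(S^1\times S^2)$ by $g$ Borromean surgeries. Performing only $j$ of them gives $(\Sigma_j\times S^1)\,\#^{2(g-j)}(S^1\times S^2)$. Insert $e$ in all these manifolds and take $g=d+1$. Every term with $j<g$ in the alternating sum vanishes, so $\dim eZ(\Sigma_g)=0$. This is impossible, because $eA$ is a retract of $eZ(\Sigma_g)$. Hence $A$ is semisimple.

We have $y^{\otimes(d+1)}=0$. Compress the curves separating the $d+1$ boundary summands. This turns the vector $Z(y^{\otimes(d+1)})$ into $Z(y)^{\otimes(d+1)}$ acted on by the iterated coproduct of $1\in A$. For each primitive idempotent $e$, its component along $e^{\otimes(d+1)}$ is a non-zero multiple of $(eZ(y))^{\otimes(d+1)}$. So $y=0$, and $Z$ is invariant under $Y$-surgery.

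In particular, Torelli groups act trivially. The last claim follows from Matveev's theorem \cite{Ma}: closed connected 3-manifolds with isomorphic first homology and linking forms are related by $Y$-surgeries.
\end{proof}

\end{document}
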